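\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\begin{center}
{\bf\Large Hilbert Space Representations of Skein Algebras of Closed Surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
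\end{center}

\noindent{\bf Abstract:} A positive invariant trace is constructed on the skein algebra of a closed surface of genus at least two, for every compact simply connected semisimple group $K$ and every $0<q<1$. It gives a Hilbert space quantization of the moduli space of flat connections for the complexification of $K$, with a unitary action of the mapping class group and normal Wilson loop operators. For $K=SU(2)$ the trace is the Yang--Mills measure, and it is shown to be positive definite.

\section{Introduction}

Let $K$ be a compact, connected, simply connected semisimple Lie group with Lie algebra $\mathfrak k$ and complexification $G$, and let $0<q<1$. The cross product algebra $\mathcal U_q(\mathfrak k)\ltimes\mathcal O(K_q)$ describes a particle moving on the quantum group $K_q$. For $K=SU(2)$ its Hilbert space representations were studied by Schm\"udgen and Wagner [SW]. They obtained a distinguished one, the Heisenberg representation, from an invariant state, and they wrote this state as a quantum trace divided by a zeta function.

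The same algebra is the building block for the phase space of a gauge theory. Roughly speaking, one attaches a copy of it to each handle of a closed surface $\Sigma$, imposes a flatness constraint and passes to gauge invariants [A], [AGS], [BFR]. The result is the skein algebra $\cS(\Sigma)$, which deforms the algebra of regular functions on the moduli space of flat $G$-connections. This moduli space is the phase space of Chern--Simons theory with complex gauge group, and for $G=SL(2,\C)$ of three-dimensional gravity with positive cosmological constant [W1]. Both holomorphic and antiholomorphic functions are observables, so the $\ast$-algebra of observables is $\X=\cS(\Sigma)\otimes\cS(\Sigma)^{op}$. The mapping class group $\Mod(\Sigma)$ acts on $\X$, and a quantization is a Hilbert space representation of the cross product $\C[\Mod(\Sigma)]\ltimes\X$.

The purpose of this paper is to construct such a representation for all $K$, all $0<q<1$ and all closed surfaces of genus $g\ge2$. The difficulty lies in the constraint. Imposing it amounts to integrating matrix coefficients over a complex quantum group. This quantum group is not amenable, and there is no general reason for such integrals to be positive.

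Remove a disc from $\Sigma$. The skein algebra of the remaining surface has a canonical functional $\Phi$, the counterpart of the Haar state. Let $\chi_\lambda$ be the boundary loop labelled by the irreducible representation $\lambda$ of $K_q$, and let $d_\lambda$ be the quantum dimension. We prove (Theorems 5.1 and 5.2) that
\begin{equation}\label{h}
h(a)=\zeta(2g-2)^{-1}\sum_\lambda d_\lambda\,\Phi(\chi_\lambda a),\qquad \zeta(s):=\sum_\lambda d_\lambda^{-s},
\end{equation}
is a $\Mod(\Sigma)$-invariant trace on $\cS(\Sigma)$ and that $h(\bar aa)\ge0$, where $a\mapsto\bar a$ is a natural antilinear automorphism. The scalar product obeys a gluing law along every simple closed curve. In the resulting Heisenberg representation, Wilson loops along disjoint simple curves are strongly commuting normal operators (Theorem 6.1), and we compute their joint distribution (Theorem 6.2). For $K=SU(2)$ the form $h(\bar ab)$ is positive definite (Theorem 6.3). Hence the Kauffman bracket skein algebra and the mapping class group modulo its centre act faithfully. In higher rank we prove definiteness on large subalgebras, but not on all of $\cS(\Sigma)$.

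The proof compares two descriptions of one form. The first is (\ref{h}), where invariance is visible but positivity is not. The second comes from cutting $\Sigma$ into two parts of positive genus. The matrix coefficients of each part turn out to be square integrable, and the form becomes the scalar product of two positive operators. This argument applies to every rigid $C^*$-tensor category with $\zeta(2)<\infty$.

For $q=1$, formula (\ref{h}) is due to Witten [W2]. For $K=SU(2)$ the trace $h$ was constructed by Bullock, Frohman and Kania-Bartoszy\'nska [BFK], and Costantino and Martelli [CM] obtained unitary representations of mapping class groups of \emph{punctured} surfaces. Buffenoir, Noui and Roche [BNR] represented the $SL(2,\C)$ observables using principal series of the quantum Lorentz group. Gaiotto and Teschner [GT] proposed the $\ast$-algebra $\X$ and predicted positive traces from supersymmetric gauge theory. They support this by explicit formulas for Lagrangian theories, which cover the case $SL(2,\C)$. As far as we know, positivity for closed surfaces and general $K$ has not been proved before, nor has definiteness for $SU(2)$ and all $q$. Our tools are string-nets [Ki], [KKR], [Wa], Ocneanu's tube algebra [GJ], [PSV], and an argument of Godement on square integrable positive definite functions ([D], Section 13.8).

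Section 2 sets up nets and their scalar products, and Section 3 defines the algebras. Section 4 contains four auxiliary lemmas. The trace and the Heisenberg representation are constructed in Section 5. Section 6 treats Wilson loops and faithfulness.

We refer to [NT] for $C^*$-tensor categories and $K_q$, to [T] for ribbon graphs, and to [S] for unbounded representations. Scalar products are linear in the second variable. Surfaces are compact and oriented, and diffeomorphisms preserve the orientation. A surface is called \emph{bordered} if each component has non-empty boundary. Throughout, $\Sigma$ is closed and connected of genus $g\ge2$. For a surface $S$ we write $S^\circ$ for $S$ with a small open disc, the \emph{hole}, removed.

\section{Nets on surfaces: general concepts}

In Sections 2, 4 and 5.1, $\cC$ is a rigid $C^*$-tensor category with simple unit $\one$ and with a countable set $\Irr$ of classes of simple objects. The material of this section is known for fusion categories [Ki], [KKR], [Wa]. We include the arguments because $\Irr$ may be infinite.

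Standard solutions of the conjugate equations make $\cC$ spherical, with a positive trace $\tr$ and dimensions $d_X=\tr\,1_X$. Each morphism space is a Hilbert space with scalar product $\tr(f^*f')$, and the Frobenius reciprocity maps (``bending a leg'') are unitary. Orthonormal bases of morphism spaces refer to this scalar product, while $\|f\|$ is the operator norm. We omit the sign $\otimes$ between objects. For $\lambda\in\Irr$ and $f\in\Hom(\lambda X,Y\lambda)$ we have
\begin{equation}\label{bend}
\dim\Hom(\lambda X,Y\lambda)\le d_Xd_Y,\qquad \|f\|^2\le d_Xd_\lambda^{-1}\,\tr(f^*f).
\end{equation}
Indeed, bending $X$ turns $f$ into $f':\lambda\to Y\lambda\bar X$. The multiplicity of $\lambda$ in $Y\lambda\bar X$ is at most $d_Xd_Y$ by comparison of dimensions. Further, $f'^*f'$ is the scalar $d_\lambda^{-1}\tr(f^*f)$, and bending back costs a factor of at most $d_X^{1/2}$ in norm.

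\subsection{The scalar product of a bordered surface}

A \emph{net} on a surface $S$ is an embedded finite oriented graph whose edges are labelled by objects and whose vertices (coupons) are labelled by morphisms. It may have legs ending at prescribed labelled points of $\partial S$, which we suppress in the notation. A net in a disc has a value, which is a morphism, and a net on a sphere has a scalar value. Let $\cN(S)$ be the linear span of all nets modulo the following relations: a linear combination of nets which agree outside a disc is zero if the same combination of their values in the disc is zero. Isotopic nets are equal in $\cN(S)$. The empty net is denoted by $1$.

The \emph{mirror image} $a^\dagger$ of a net $a$ is the net on the oppositely oriented surface obtained by reversing all arrows and replacing all morphisms by their adjoints. In a disc its value is the adjoint of the value of $a$.

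Let $S$ be bordered and let $DS=\partial(S\times[0,1])$ be its double. Choose a system $E$ of disjoint proper arcs which cut $S$ into discs $v$. Let $x$ be a net on $DS$ transversal to the circles $De$, $e\in E$, and let $U_e$ be the tensor product of the labels crossing $De$. Cut $DS$ along these circles. Close the two sides of $De$ by discs with coupons $\phi_e$ and $\phi_e^*$, where $\phi_e$ runs through an orthonormal basis of $\Hom(\one,U_e)$. This produces nets on the spheres $Dv$. Let $Z(x)$ be the product of their values, summed over all choices of the $\phi_e$. For nets $a,b$ on $S$ with the same legs we put
$$
\ip ab_S:=Z(a^\dagger\cup b),
$$
where $b$ lies in the top face and $a^\dagger$ in the bottom face of $S\times[0,1]$.

\mn{\bf Lemma 2.1} {\it {\rm(i)} $Z$ is a linear functional on $\cN(DS)$ which does not depend on $E$.\\
{\rm(ii)} $\ip\cdot\cdot_S$ is a positive definite scalar product on $\cN(S)$, and it is invariant under diffeomorphisms.\\
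{\rm(iii)} Let $S_e$ be $S$ cut along a proper arc $e$. If $a$ and $b$ cross $e$ with total labels $Y$ and $X$, respectively, then
\begin{equation}\label{arc}
\ip ab_S=\sum\nolimits_\phi\ip a{\phi\, b\,\phi^\dagger}_{S_e}.
\end{equation}
Here $\phi$ runs through an orthonormal basis of $\Hom(X,Y)$, and $\phi$ and its mirror image are attached to the legs of $b$ on the two banks of $e$.}

\mn{\bf Proof.} (i): The number $Z(x)$ does not depend on the bases. It does not depend on the starting point for the product $U_e$, because cyclic rotation of legs is unitary. The morphism $\sum\phi_e\phi_e^*$ is the projection onto the $\one$-isotypic part of $U_e$. It is natural in $U_e$, so coupons, cups and caps can be moved across $De$. Hence $Z$ is invariant under isotopies. As every disc can be moved off the circles, $Z$ respects the relations.

Suppose that $e$ separates two different discs. Deleting $e$ from $E$ does not change $Z$, since $f'f=\sum(f'\phi_e)(\phi_e^*f)$ for $f:\one\to U_e$ and $f':U_e\to\one$. Any two systems are related by isotopies, such deletions and their inverses [H].

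(ii): By semisimplicity, $\cN(S)$ is spanned by nets which cross each $e\in E$ once, with a label $X_e\in\Irr$, and have one coupon in each disc. Two such nets with different labels are orthogonal. For equal labels the definition gives
$$
\ip ab_S=\prod\nolimits_e d_{X_e}^{-1}\ \prod\nolimits_v\tr(a_v^*b_v).
$$
Thus the form is positive definite. Its invariance follows from (i).

(iii): Complete $e$ to a system $E$ and apply the definition of $Z$.\qed

\subsection{Tubes}

Let $\cT(X,Y)$ be the space of nets on an annulus with one incoming leg $X$ on one boundary circle and one outgoing leg $Y$ on the other. Its elements are called \emph{tubes}. They are composed by gluing annuli, and $t^\dagger\in\cT(Y,X)$ is the mirror image of $t$ in the core circle. Cutting along a radial arc gives an orthogonal decomposition
\begin{equation}\label{tube}
\cT(X,Y)=\bigoplus_{\lambda\in\Irr}\Hom(\lambda X,Y\lambda),\qquad \ip t{t'}=d_\lambda^{-1}\tr(t^*t')
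\end{equation}
on the summand $\lambda$, where the label $\lambda$ runs once around the annulus. Let $B_\lambda(X,Y)$ be a basis of this summand which is orthonormal for (\ref{tube}). The algebra $\cT(\one,\one)$ is the fusion algebra of $\cC$. The core circles $\chi_\lambda$ labelled by $\lambda$ form an orthonormal basis of it, and $\chi_\lambda^\dagger=\chi_{\bar\lambda}$.

If a boundary circle of a bordered surface $S$ carries a single leg, a tube $t$ can be glued to it. We write $tb$ if the leg of $b$ is outgoing and $bt$ if it is incoming. In $DS$ the glued annulus can be slid from the top face to the bottom face. Therefore
\begin{equation}\label{adj}
\ip a{tb}_S=\ip{t^\dagger a}b_S,\qquad \ip a{bt}_S=\ip{at^\dagger}b_S.
\end{equation}

\mn{\bf Lemma 2.2} {\it The functional $\tau(t):=\ip{1_X}t$ is a faithful positive trace on the unital $\ast$-algebra $\cT(X,X)$, and $\tau(s^\dagger t)=\ip st$. For every tube $t$, the maps $b\mapsto tb$ and $b\mapsto bt$ are bounded.}

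\mn{\bf Proof.} By (\ref{adj}), $\tau(s^\dagger t)=\ip st=\tau(ts^\dagger)$. Let $u\in\cT(X,\lambda X\bar\lambda)$ consist of a straight strand $X$ and a strand $\lambda$ which starts and ends next to its end point and runs around the annulus. In $u^\dagger u$ the $\lambda$-strands form a contractible loop, so $u^\dagger u=d_\lambda 1_X$. Each $t$ in the summand $\lambda$ is of the form $\phi u$ with a morphism $\phi$ of $\cC$. Hence $d_\lambda\|\phi\|^2 1_X-t^\dagger t$ is of the form $s^\dagger s$. By (\ref{adj}), $b\mapsto tb$ and $b\mapsto bt^\dagger$ are bounded.\qed

\section{Skein algebras and their cross products}

Let $\cC$ be the category of finite dimensional unitary representations of $K_q$. Its simple objects are labelled by the dominant weights, and $d_\lambda\ge q^{-2(\lambda,\rho)}$. Thus $d_\lambda$ grows exponentially, and $\zeta(s)<\infty$ for all $s>0$. The fusion algebra is the span of the irreducible characters of $K$. We denote these also by $\chi_\lambda$, and $\tau$ is the Haar integral of $K$.

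With its standard spherical structure $\cC$ is a ribbon category. Since $q$ is real, the twist is self-adjoint and the braiding satisfies $\sigma_{V,W}^*=\sigma_{W,V}$.

\subsection{The algebra $\cS(S)$ and its conjugation}

Let $\cS(S)$ be the span of the $\cC$-coloured ribbon graphs in the interior of $S\times[0,1]$, modulo the relations which hold between their Reshetikhin--Turaev values in balls. The product $ab$ is obtained by placing $a$ below $b$. A net without legs is a ribbon graph in a horizontal layer. Conversely, a ribbon graph projects to a net if crossings and twists are read as coupons. In this way we identify $\cS(S)$ with $\cN(S)$. For bordered $S$ we define
$$
\Phi(a):=\ip1a_S,\qquad a\in\cS(S).
$$

For a ribbon graph $a$, let $\bar a$ be the same embedded graph with front and back of the ribbons interchanged, all arrows reversed, and all morphisms replaced by their adjoints.

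\mn{\bf Lemma 3.1} {\it {\rm(i)} The map $a\mapsto\bar a$ is an involutive antilinear automorphism of $\cS(S)$ which commutes with diffeomorphisms.\\
{\rm(ii)} If $S$ is bordered, then $\ip ab_S=\Phi(\bar ab)$.}

\mn{\bf Proof.} (i): Draw the part of $a$ inside a ball as a planar diagram, and rotate the ball by $\pi$ about the horizontal axis of the diagram. This brings $\bar a$ into standard position. Its diagram is the reflected one, with adjoint coupons, with the same twists, and with $\sigma_{W,V}$ in place of $\sigma_{V,W}$. Its value is therefore the adjoint of the value of $a$, so the relations are preserved. The position of the graph in $S\times[0,1]$ is unchanged, hence $\overline{ab}=\bar a\bar b$.

(ii): The definition of $Z$ extends to ribbon graphs in $S\times[0,1]$. One inserts the projection $\sum\phi_e\phi_e^*$ at each disc $e\times[0,1]$, cuts, and evaluates in the balls $v\times[0,1]$. By naturality of the projection this gives a functional $Z'$ on $\cS(S)$. On nets in the boundary $DS$, framed by the outer normal, $Z'$ agrees with $Z$. Taking nets in the top face we see that $Z'=\Phi$. If $a$ and $b$ are nets, then $a^\dagger$ in the bottom face is the ribbon graph $\bar a$, so $a^\dagger\cup b=\bar ab$.\qed

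\subsection{The $\ast$-algebra $\C[\Mod(\Sigma)]\ltimes\X$}

By Lemma 3.1(i), $\X:=\cS(\Sigma)\otimes\cS(\Sigma)^{op}$ is a $\ast$-algebra with involution
$$
(a\otimes b)^*:=\bar b\otimes\bar a,
$$
and $\Mod(\Sigma)$ acts on it by $\ast$-automorphisms. The cross product $\ast$-algebra $\C[\Mod(\Sigma)]\ltimes\X$ is generated by $\X$ and the elements $\gamma\in\Mod(\Sigma)$, with $\gamma^*=\gamma^{-1}$ and the cross relation $\gamma x\gamma^{-1}=\gamma(x)$.

For an oriented simple closed curve $c$, let $W_c(\chi_\lambda)\in\cS(\Sigma)$ be the curve $c$ labelled by $\lambda$. By linear extension we obtain the \emph{Wilson loops} $W_c(f)$. The map $f\mapsto W_c(f)$ is a homomorphism of the fusion algebra, and $\overline{W_c(f)}=W_c(\bar f)$.

\section{Four auxiliary lemmas}

We return to a general category $\cC$. For a net $b$ on $S^\circ$, the net $\chi_\lambda b$ is $b$ together with a $\lambda$-loop around the hole.

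\mn{\bf Lemma 4.1} {\it If $S$ is bordered and $a,b$ are nets on $S^\circ$ without legs at the hole, then
$$
\ip ab_S=\sum\nolimits_\lambda d_\lambda\ip a{\chi_\lambda b}_{S^\circ},
$$
and only finitely many terms are non-zero.}

\mn{\bf Proof.} Choose a system $E$ for $S$ such that the hole lies inside one of the discs $v$. Adding an arc from the hole to $\partial S$ inside $v$ gives a system for $S^\circ$. Cut $D(S^\circ)$ only along the circles $De$, $e\in E$. The pieces are the same spheres as for $S$, except that $Dv$ is replaced by the torus $D(v^\circ)$.

The net $x$ which $a^\dagger\cup b$ induces on this torus misses the boundary of the hole. It thus lies in an annulus, and it equals a finite sum $\sum n_\mu\chi_\mu$. On the torus, $Z(\chi_\mu\chi_\lambda)=\delta_{\mu,\bar\lambda}$. Hence $\sum_\lambda d_\lambda Z(x\chi_\lambda)=\sum_\mu n_\mu d_\mu$, which is the value of $x$ on the sphere $Dv$.\qed

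\medskip
Let $c$ be a simple closed curve in $S$ through the hole, so that $e=c\cap S^\circ$ is an arc. Cutting $S^\circ$ along $e$ gives the surface $S_c$ obtained by cutting $S$ along $c$. Any net on $S^\circ$ can be arranged to cross $e$ once. It then defines a net on $S_c$ with one leg on each new boundary circle.

\mn{\bf Lemma 4.2} {\it Suppose that $S^\circ$ is bordered and that $a$ and $b$ cross $e$ once, with labels $Y$ and $X$, respectively. Then}
$$
d_\lambda\ip a{\chi_\lambda b}_{S^\circ}=\sum\nolimits_{t\in B_\lambda(X,Y)}\ip a{t\,b\,t^\dagger}_{S_c}.
$$

\noindent{\bf Proof.} The loop $\chi_\lambda$ crosses $e$ near both ends, in opposite directions. We may thus apply (\ref{arc}) with an orthonormal basis $\{\phi\}$ of $\Hom(\lambda X\bar\lambda,Y)$. On one bank, $\phi$ and half of the loop form a tube $t_\phi$ in the summand $\lambda$. On the other bank we find its mirror image $t_\phi^\dagger$. By (\ref{tube}), the tubes $d_\lambda^{1/2}t_\phi$ form an orthonormal basis of this summand.\qed

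\medskip
The next lemma is the basic estimate. Let $S$ be connected of genus $k\ge1$ with one boundary circle. Fix a system $E$ of $2k$ arcs whose complement is a single disc. Let $a$ and $b$ be nets with single outgoing legs $Y$ and $X$, respectively, which cross $e\in E$ with total labels $Y_e$ and $X_e$. Their values $a_0$ and $b_0$ in the disc are regarded as morphisms with source $\one$.

\mn{\bf Lemma 4.3} {\it For $t\in\Hom(\lambda X,Y\lambda)$, regarded as a tube, we have
\begin{equation}\label{est}
|\ip a{tb}_S|\le d_\lambda^{1-2k}\,\|t\|\,\|a_0\|\,\|b_0\|\prod\nolimits_{e}d_{X_e}^2d_{Y_e}.
\end{equation}
Moreover, $\ip1{\chi_\lambda}_S=d_\lambda^{1-2k}$. If $\zeta(2)<\infty$, then $t\mapsto\ip a{tb}_S$ is continuous on $\cT(X,Y)$ for the scalar product {\rm(\ref{tube})}. The same holds for incoming legs.}

\mn{\bf Proof.} The $\lambda$-strand of $tb$ follows the boundary and crosses each arc twice. Apply (\ref{arc}) to all arcs. By (\ref{bend}), for each $e$ we sum over at most $d_{X_e}d_{Y_e}$ basis vectors $\phi_e$.

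Each term is the value of a net on a sphere. The $\lambda$-strands of this net form a single circle, which passes through $t$ and the $4k$ coupons $\phi_e$, $\phi_e^\dagger$. On one side of the circle lies $b_0$, and on the other side lies $a_0^*$. The value is therefore the trace of the endomorphism
$$
(a_0^*\otimes1_\lambda)\circ\psi_{4k+1}\circ\cdots\circ\psi_1\circ(1_\lambda\otimes b_0)
$$
of $\lambda$, where each $\psi_j$ moves $\lambda$ past one leg of $b_0$. Up to tensoring with identities, one $\psi_j$ is $t$. The others are unit vectors of $\Hom(\lambda X_e,Y_e\lambda)$ or $\Hom(\lambda\bar X_e,\bar Y_e\lambda)$, one of each kind for every $e$. By (\ref{bend}) these have norm at most $(d_{X_e}/d_\lambda)^{1/2}$. The trace contributes a factor $d_\lambda$, and (\ref{est}) follows.

For $a=b=1$ and $t=\chi_\lambda$ there is a single term, which is a $\lambda$-circle multiplied by $d_\lambda^{-2k}$.

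By (\ref{bend}) and (\ref{tube}), $B_\lambda(X,Y)$ has at most $d_Xd_Y$ elements, each of operator norm at most $d_X^{1/2}$. Hence
$$
\sum_\lambda\sum_{t\in B_\lambda(X,Y)}|\ip a{tb}_S|^2\le{\rm const.}\sum_\lambda d_\lambda^{2-4k}\le{\rm const.}\,\zeta(2).
$$
The case of incoming legs is the mirror image.\qed

\medskip
The last lemma is Godement's argument.

\mn{\bf Lemma 4.4} {\it Let $\cB$ be a unital $\ast$-algebra with a faithful positive trace $\tau$ such that left multiplications are bounded on $L^2(\cB,\tau)$. Let $h_1,h_2\in L^2(\cB,\tau)$, and suppose that the functionals $\ip{h_i}\cdot$ are positive on $\cB$. Then $h_1$ and $h_2$ are positive operators, and $\ip{h_1}{h_2}\ge0$.}

\mn{\bf Proof.} The trace extends to a faithful normal finite trace on the von Neumann algebra $\mathfrak M$ generated by $\cB$, and $L^2(\cB,\tau)=L^2(\mathfrak M,\tau)$. The functional $\ip{h_i}\cdot$ is normal on $\mathfrak M$. By Kaplansky's density theorem it is positive. Hence its density $h_i^*$ is a positive operator affiliated with $\mathfrak M$, and $\ip{h_1}{h_2}=\tau(h_1^{1/2}h_2h_1^{1/2})\ge0$.\qed

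\section{Invariant functionals and Heisenberg representations}

\subsection{The scalar product of a closed surface}

Every net on $\Sigma$ can be moved off the hole. Lemma 4.1 suggests the definition
\begin{equation}\label{closed}
\ip ab_\Sigma:=\sum\nolimits_\lambda d_\lambda\ip a{\chi_\lambda b}_{\Sigma^\circ}.
\end{equation}

\mn{\bf Theorem 5.1} {\it Suppose that $\zeta(2)<\infty$.\\
{\rm(i)} The series {\rm(\ref{closed})} converges absolutely and defines a positive semidefinite hermitian form on $\cN(\Sigma)$, with $\ip11_\Sigma=\zeta(2g-2)$.\\
{\rm(ii)} This form does not depend on the hole and is invariant under $\Mod(\Sigma)$.\\
{\rm(iii)} Let $S$ be $\Sigma$ or a bordered surface, and let $c$ be a simple closed curve in its interior. If $a$ and $b$ cross $c$ once, with labels $Y$ and $X$, respectively, then}
\begin{equation}\label{glue}
\ip ab_S=\sum_\lambda\sum_{t\in B_\lambda(X,Y)}\ip a{t\,b\,t^\dagger}_{S_c}.
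\end{equation}

\noindent{\bf Proof.} {\bf Step 1.} By Lemma 4.3 the terms of (\ref{closed}) are $O(d_\lambda^{2-2g})$, and for $a=b=1$ they equal $d_\lambda^{2-2g}$. So (\ref{closed}) defines a sesquilinear form $Q$ on $\cN(\Sigma^\circ)$. It is hermitian by (\ref{adj}), because $\chi_\lambda^\dagger=\chi_{\bar\lambda}$ and $d_\lambda=d_{\bar\lambda}$.

Since $g\ge2$, there is a curve $c$ through the hole which divides $\Sigma$ into two surfaces $S_1$ and $S_2$ of positive genus. Let $\xi\in\cN(S_1)$ have an outgoing leg and $\eta\in\cN(S_2)$ an incoming leg with the same label. Joining the legs gives an element $\eta\cdot\xi$ of $\cN(\Sigma^\circ)$. Every element is a finite sum of such products. Taking the direct sum of their labels, we can write it as a single product.

Let $\eta'\cdot\xi'$ have label $Y$ and $\eta\cdot\xi$ label $X$. By Lemma 4.3 there are vectors $h_1,h_2$ in the Hilbert space completion of $\cT(X,Y)$ such that
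\begin{equation}\label{dens}
\ip{\xi'}{t\xi}_{S_1}=\ip{h_1}t,\qquad\ip\eta{\eta't}_{S_2}=\ip{h_2}t,\qquad t\in\cT(X,Y).
\end{equation}
Lemma 4.2, formula (\ref{adj}) and Parseval's identity give
\begin{equation}\label{fusion}
Q(\eta'\cdot\xi',\eta\cdot\xi)=\sum_\lambda\sum_{t\in B_\lambda(X,Y)}\ip{\xi'}{t\xi}_{S_1}\,\overline{\ip\eta{\eta't}_{S_2}}=\ip{h_1}{h_2}.
\end{equation}

\noindent{\bf Step 2.} Take $\xi'=\xi$ and $\eta'=\eta$. By (\ref{adj}), both functionals in (\ref{dens}) are positive on $\cT(X,X)$. Lemma 4.4 applies to this algebra by Lemma 2.2. Hence (\ref{fusion}) shows that $Q$ is positive semidefinite.

\mn{\bf Step 3.} We show that $Q$ passes to $\cN(\Sigma)$. First we claim that
\begin{equation}\label{bal}
Q(a,\eta\cdot s\xi)=Q(a,\eta s\cdot\xi)
\end{equation}
for every tube $s$ for which the two sides make sense. Write $a=\eta'\cdot\xi'$, and let $h_1$ and $h_2$ be attached to $\xi',\xi$ and to $\eta,\eta'$ as in (\ref{dens}). Right multiplication by $s$ is bounded, and its adjoint is right multiplication by $s^\dagger$. Thus replacing $\xi$ by $s\xi$ changes $h_1$ into $h_1s^\dagger$, and replacing $\eta$ by $\eta s$ changes $h_2$ into $h_2s$. Since $\ip{h_1s^\dagger}{h_2}=\ip{h_1}{h_2s}$, the claim follows from (\ref{fusion}).

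By general position, the kernel of $\cN(\Sigma^\circ)\to\cN(\Sigma)$ is spanned by differences $b-b'$, where $b'$ arises from $b$ by sliding one edge across the hole. After an isotopy this edge crosses $c$ next to the hole. If $b=\eta\cdot\xi$, then $b'=\eta s^{-1}\cdot s\xi$, where $s$ is the invertible tube which carries this edge once around the annulus. By (\ref{bal}), $Q(a,b')=Q(a,b)$. This proves (i).

\mn{\bf Step 4.} By Lemma 2.1(ii), a diffeomorphism of $\Sigma$ carries the form defined by one hole into the form defined by the image of this hole. Any two holes are related by a diffeomorphism isotopic to the identity, and such a diffeomorphism acts trivially on $\cN(\Sigma)$. This proves (ii). For (iii) we place the hole on $c$ and combine Lemma 4.2 with (\ref{closed}) or with Lemma 4.1.\qed

\mn{\bf Remark.} For $K_q$ the tubes form, up to Morita equivalence, the convolution algebra of the Drinfeld double of $K_q$, that is, of the complex quantum group $G_q$ [NY]. The sum (\ref{closed}) is the integral over $G_q$ mentioned in the introduction, and (\ref{fusion}) is the scalar product of a relative tensor product over the group von Neumann algebra. We shall not use this interpretation.

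\subsection{The Heisenberg representation}

From now on $\cC$ is the category of Section 3, and we put
$$
h(a):=\zeta(2g-2)^{-1}\ip1a_\Sigma,\qquad a\in\cS(\Sigma).
$$
This is formula (\ref{h}).

\mn{\bf Theorem 5.2} {\it {\rm(i)} The functional $h$ is a $\Mod(\Sigma)$-invariant trace on $\cS(\Sigma)$ such that $h(1)=1$ and $h(\bar aa)\ge0$ for all $a$.\\
{\rm(ii)} The set $\cJ:=\{a:h(\bar aa)=0\}$ is a two-sided ideal. Let $\cH$ be the completion of $\cS(\Sigma)/\cJ$ for the scalar product $h(\bar ab)$. The formulas
$$
\pi_h(a\otimes b)\,x=axb,\qquad\pi_h(\gamma)\,x=\gamma(x),\qquad\gamma\in\Mod(\Sigma),
$$
define a $\ast$-representation of $\C[\Mod(\Sigma)]\ltimes\X$ on the dense domain $\cS(\Sigma)/\cJ$ of $\cH$. In particular, $\Mod(\Sigma)$ acts by unitaries.}

\mn{\bf Proof.} The loops $\chi_\lambda$ are central in $\cS(\Sigma^\circ)$. Lemma 3.1(ii) therefore gives $\ip a{\chi_\lambda b}_{\Sigma^\circ}=\Phi(\chi_\lambda\bar ab)$, so that
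$$
h(\bar ab)=\zeta(2g-2)^{-1}\ip ab_\Sigma.
$$
Normalization, positivity and invariance follow from Theorem 5.1. Since the form is hermitian, we have $h(\bar x)=\overline{h(x)}$ and hence
$$
h(\bar ab)=\overline{h(\bar ba)}=h(b\bar a).
$$
So $h$ is a trace. It follows that
$$
\ip x{ayb}_\Sigma=\ip{\bar bx\bar a}y_\Sigma.
$$
Together with the Cauchy--Schwarz inequality, this shows that $\cJ$ is a two-sided ideal and that $\pi_h$ preserves the involution of $\X$. The cross relation is obvious.\qed

\medskip
The vector $1$ is cyclic for $\X$ and fixed by $\Mod(\Sigma)$. In the terminology of [SW], Definition 5.4, the closure of $\pi_h$ is the Heisenberg representation of the invariant state $a\otimes b\mapsto h(ab)$ on $\X$.

\section{Wilson loops and faithfulness}

\subsection{Normality of Wilson loops}

Let $c_1,\dots,c_r$ be disjoint oriented simple closed curves on $\Sigma$, and let $\cP$ be the commutative algebra generated by their Wilson loops. Then $\cP\otimes\cP$ is a commutative $\ast$-subalgebra of $\X$.

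\mn{\bf Theorem 6.1} {\it For $x\in\cP\otimes\cP$, the closure of $\pi_h(x)$ is normal, and its adjoint is the closure of $\pi_h(x^*)$. These normal operators strongly commute.}

\mn{\bf Proof.} Let $y$ be a net on $\Sigma^\circ$. With the notation of Lemma 4.3, formulas (\ref{est}) and (\ref{closed}) give
\begin{equation}\label{norm}
h(\bar yy)\le\|y_0\|^2\prod\nolimits_ed_{X_e}^3.
\end{equation}
Fix $x$ and a net $a$. In what follows $C$ denotes constants independent of $n\ge1$.

The element $\pi_h(x)^na$ is a linear combination of diagrams $y$, and the absolute values of the coefficients add up to at most $C^n$. Each $y$ consists of $a$ and at most $Cn$ parallel copies of the curves $c_i$. These lie above or below $a$ and carry labels from a fixed finite set. They do not cross each other, and each of them crosses $a$ and the arcs of $E$ a bounded number of times.

Hence $d_{X_e}\le C^n$. Further, $y_0$ is a composite of $O(n)$ morphisms $1\otimes f\otimes1$, where $f$ belongs to a fixed finite set of coupons, crossings, cups and caps. Thus $\|y_0\|\le C^n$. By (\ref{norm}), the norm of $\pi_h(x)^na$ in $\cH$ is at most $C^n$.

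So every vector of the domain is analytic for $\pi_h(x)$. By Nelson's theorem, $\pi_h(x)$ is essentially self-adjoint whenever $x=x^*$. For a $\ast$-representation of a commutative $\ast$-algebra, this property is equivalent to the assertions of the theorem ([S], Section 9.1).\qed

\subsection{The distribution of Wilson loops}

Now let $c_1,\dots,c_r$, $r=3g-3$, be a decomposition of $\Sigma$ into pairs of pants $P$. We define
$$
I(x,y,z):=\sum\nolimits_\lambda d_\lambda^{-1}\,\overline{\chi_\lambda(x)\chi_\lambda(y)\chi_\lambda(z)},\qquad x,y,z\in K.
$$
As $d_\lambda$ grows exponentially, $I$ is real analytic. For $x\in K^r$ put
$$
\varrho(x):=\zeta(2g-2)^{-1}\prod\nolimits_PI(x_i^{\pm1},x_j^{\pm1},x_k^{\pm1}).
$$
Here $c_i,c_j,c_k$ are the cuffs of $P$, and the sign is $+$ if the cuff is oriented as the boundary of $P$. The integral of $\prod_PI$ is the partition function of $q$-deformed Yang--Mills theory, which appears in physics as a Schur index [GRRY].

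\mn{\bf Theorem 6.2} {\it {\rm(i)} The function $\varrho$ is positive almost everywhere, and
\begin{equation}\label{distr}
h\big(W_{c_1}(f_1)\cdots W_{c_r}(f_r)\big)=\int_{K^r}f_1(x_1)\cdots f_r(x_r)\,\varrho(x)\,dx.
\end{equation}
In particular, $\cP\cap\cJ=\{0\}$ and $\cH$ is infinite dimensional.\\
{\rm(ii)} Suppose that a simple closed curve divides $\Sigma$ into surfaces $S_1$ and $S_2$ of positive genus. Then the map $\cS(S_1)\to\cH$ is injective.}

\mn{\bf Proof.} (i): Consider a pair of pants whose cuffs are oriented as the boundary and carry the loops $\chi_\lambda,\chi_\mu,\chi_\nu$. Cut it along two arcs which join the third cuff to the other two. By (\ref{arc}), the value of $\Phi$ is zero unless $\lambda=\mu=\nu$, and then it is $d_\lambda^{-2}d_\lambda=d_\lambda^{-1}$.

We may assume that the $f_i$ are characters. Apply (\ref{glue}) with $X=Y=\one$ to $c_1,\dots,c_r$ in turn. All terms are non-negative, so the order of summation is irrelevant. We obtain a sum over one label $\lambda_P$ for each pair of pants, namely
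$$
\ip1{W_{c_1}(f_1)\cdots W_{c_r}(f_r)}_\Sigma=\sum_{(\lambda_P)}\prod_Pd_{\lambda_P}^{-1}\prod_i\int_Kf_i\,\overline{\chi_{\lambda_{P(i)}}}\,\chi_{\lambda_{P'(i)}}\,dx.
$$
Here $P(i)$ and $P'(i)$ are the pants adjacent to $c_i$, and $c_i$ is oriented as the boundary of $P(i)$. This is (\ref{distr}).

By Theorem 5.2, $\int|f|^2\varrho\,dx\ge0$ for all linear combinations $f$ of characters of $K^r$. These are uniformly dense in the continuous class functions, so $\varrho\ge0$. Being real analytic with integral one, $\varrho$ is positive almost everywhere. Hence $\int|f|^2\varrho\,dx>0$ for $f\ne0$.

(ii): Let $0\ne a\in\cS(S_1)$. We use (\ref{fusion}) with $X=Y=\one$, $\xi=\xi'=a$ and $\eta=\eta'=1$. It gives $\ip aa_\Sigma=\int_Kh_1h_2\,dx$, where $h_1$ and $h_2$ are non-negative class functions by Lemma 4.4. We have $\int h_1\,dx=\ip aa_{S_1}>0$. By Lemma 4.3, $h_2=\sum d_\lambda^{1-2k}\chi_\lambda$, where $k$ is the genus of $S_2$. This function is real analytic and non-zero, hence positive almost everywhere. Thus $\ip aa_\Sigma>0$.\qed

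\subsection{The case $K=SU(2)$}

Let $K=SU(2)$. To a framed link with $k$ components we assign $(-1)^k$ times the same link coloured by the two-dimensional representation. This identifies the Kauffman bracket skein algebra with $\cS:=\cS(\Sigma)$. Its parameter is $A=-q^{1/2}$ or $A=-q^{-1/2}$, depending on the convention for crossings. The isotopy classes of multicurves without contractible components form a basis of $\cS$, and $a\mapsto\bar a$ conjugates the coefficients in this basis. The trace $h$ is the normalized Yang--Mills measure of [BFK].

\mn{\bf Theorem 6.3} {\it For $K=SU(2)$ and every $0<q<1$ we have $h(\bar aa)>0$ for all non-zero $a\in\cS$.}

\mn{\bf Corollary 6.4} {\it The Kauffman bracket skein algebra acts faithfully on its domain in $\cH$. The unitary representation of $\Mod(\Sigma)$ is faithful for $g\ge3$, and for $g=2$ its kernel is generated by the hyperelliptic involution.}

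\medskip
Indeed, by Theorem 6.3 the kernel consists of the mapping classes which fix the isotopy class of every unoriented simple closed curve. These form the centre of $\Mod(\Sigma)$, which is as stated [FM].

\mn{\bf Proof of Theorem 6.3.} Choose a pants decomposition in which each $c_i$ is adjacent to two different pairs of pants. (As dual graph one can take a cycle of length $2g-2$ with every second edge doubled.) Then $\cP=\C[c_1,\dots,c_r]$. By Theorem 6.2(i) it suffices to show that every non-zero two-sided ideal of $\cS$ contains a non-zero element of $\cP$. We do this by a weight decomposition. The description of skein algebras by difference operators in Dehn--Thurston coordinates, on which it is modelled, is developed in [DS].

\mn{\bf Step 1.} For $n\in\N_0^r$, let $\cS_n$ be the span of the multicurves whose geometric intersection number with $c_i$ is at most $n_i$ for all $i$. Let $\cS_n'$ be the sum of the spaces $\cS_{n'}$ with $n'\le n$ and $n'\ne n$. These spaces are $\cP$-bimodules, and $\cS_0=\cP$.

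We use Dehn's parametrization of multicurves [PH]. Multicurves with intersection vector $n$ exist if and only if the sum of the $n_i$ around each pair of pants is even. They are then classified by twist numbers, which range over $\Z$ if $n_i>0$ and over $\N_0$ if $n_i=0$. Let $T_i$ be the operator on $\cS_n/\cS_n'$ which raises the $i$-th twist number by one.

Let $L_i$ and $R_i$ denote left and right multiplication by $c_i$. If $n_i=0$, then $L_i=R_i=T_i$ on $\cS_n/\cS_n'$. If $n_i>0$, we resolve the $n_i$ crossings with $c_i$. All resolutions except the two uniform ones create a turn-back and lie in $\cS_n'$. With a suitable sign convention for the twist, we get on $\cS_n/\cS_n'$
\begin{equation}\label{LR}
L_i=A^{n_i}T_i+A^{-n_i}T_i^{-1},\qquad R_i=A^{-n_i}T_i+A^{n_i}T_i^{-1}.
\end{equation}
In particular, $\cS$ is a free right $\cP$-module.

Embed $\cP$ into the field $\F:=\C(z_1,\dots,z_r)$ by $c_i\mapsto z_i+z_i^{-1}$, and consider the left $\cS$-module $M:=\cS\otimes_\cP\F$. For $m\in\Z^r$ put
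$$
\ell_i(m):=A^{2m_i}z_i+A^{-2m_i}z_i^{-1}.
$$
On $(\cS_n/\cS_n')\otimes_\cP\F$, the operator $T_i$ has the eigenvalues $A^{n_i}z_i^{\pm1}$ if $n_i>0$. By (\ref{LR}), the $L_i$ have on this space the simple joint eigenvalues $\ell(m)$, where $m_i=\pm n_i$. The points $\ell(m)\in\F^r$ are pairwise distinct. Therefore
$$
M=\bigoplus\nolimits_mM_m,
$$
where $c_i$ acts on the one-dimensional space $M_m$ by $\ell_i(m)$, and $m$ runs through the vectors with even sum around each pair of pants. We have $M_0=\F\cdot1$. Choose a basis vector in each $M_m$, and let $x_{m'm}\in\F$ be the matrix entries of $x\in\cS$.

\mn{\bf Step 2.} For $k\ge1$ we define
$$
p_k(u,v):=u^2+v^2-(A^{2k}+A^{-2k})uv+(A^{2k}-A^{-2k})^2.
$$
By (\ref{LR}), $p_{n_i}(L_i,R_i)$ maps $\cS_n$ into $\cS_n'$ if $n_i>0$. Moreover, $p_k(\ell_i(m'),\ell_i(m))=0$ if and only if $m_i'=m_i\pm k$.

Let $x\in\cS$. A suitable product $p(L,R)$ of operators $p_k(L_i,R_i)$ maps $x$ to a polynomial $u\in\cP$. Comparing diagonal entries gives $x_{mm}=u(\ell(m))/p(\ell(m),\ell(m))$. Hence
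\begin{equation}\label{univ}
x_{mm}\ \text{ is obtained from }x_{00}\text{ by the substitution }z_j\mapsto A^{2m_j}z_j.
\end{equation}

\noindent{\bf Step 3.} Fix $i$, and let $e_i$ be the $i$-th unit vector of $\Z^r$. The two pairs of pants adjacent to $c_i$ form a sphere with four holes. By [BP], it contains simple closed curves $b$ and $b'$, each meeting $c_i$ twice, such that $(x_1,x_2,x_3):=(c_i,b,b')$ satisfy
\begin{equation}\label{AW}
A^2x_kx_{k+1}-A^{-2}x_{k+1}x_k=(A^4-A^{-4})x_{k+2}+(A^2-A^{-2})w_{k+2}
\end{equation}
for $k\in\Z/3$. Here the $w_k$ are polynomials in the boundary curves, hence in the $c_j$ with $j\ne i$.

The curve $b$ commutes with $c_j$ for $j\ne i$, and $p_2(L_i,R_i)b\in\cS'_{2e_i}=\cP$. Thus $b_{m'm}=0$ unless $m'\in\{m,m\pm2e_i\}$. We claim that
$$
F_m:=b_{m,m+2e_i}\,b_{m+2e_i,m}\ne0\quad\text{for all }m.
$$
For $k=0,1,2$ we have
$$
(bc_i^kb)_{mm}=\ell_i(m+2e_i)^kF_m+\ell_i(m)^kb_{mm}^2+\ell_i(m-2e_i)^kF_{m-2e_i}.
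$$
We solve this Vandermonde system for $F_m$ and apply (\ref{univ}). This shows that $F_m$ is obtained from $F_0$ by the substitution $z_j\mapsto A^{2m_j}z_j$. So if the claim fails, then all $F_m$ vanish.

Assume that this is the case. By (\ref{AW}) for $k=1$, each off-diagonal entry of $b'$ is a multiple of the corresponding entry of $b$. Hence $(bb')_{00}=(b'b)_{00}=\beta\beta'$, where $\beta:=b_{00}$ and $\beta':=b'_{00}$. Put $\ell:=z_i+z_i^{-1}$ and $\delta:=A^2+A^{-2}$. The $(0,0)$-entries of the relations (\ref{AW}) now read
$$
\ell\beta=\delta\beta'+w_3,\qquad\beta\beta'=\delta\ell+w_1,\qquad\ell\beta'=\delta\beta+w_2.
$$
The $w_k$ do not depend on $z_i$. By the first and third equations, $\beta$ and $\beta'$ tend to zero as $z_i\to\infty$. This contradicts the second equation, and the claim is proved.

\mn{\bf Step 4.} Let $\mathcal I$ be a non-zero two-sided ideal of $\cS$. Since $\cS$ is free over $\cP$, the space $M':=\mathcal I\otimes_\cP\F$ is a non-zero submodule of $M$. It is a sum of weight spaces, so it contains some $M_m$.

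The algebra $\cS$ is graded by the intersection numbers with the $c_i$ modulo $2$, and $M_m$ has degree $m$ modulo $2$. Choose a multicurve $\alpha$ with intersection vector $(|m_1|,\dots,|m_r|)$. As $\cS$ has no zero divisors [PS], $\alpha$ acts injectively on $M$. Hence $\alpha M_m\ne\{0\}$, and $M'$ contains a space $M_{m'}$ with $m'\in2\Z^r$.

By Step 3, if $M'$ contains $M_{m'}$, then it contains $M_{m'\pm2e_i}$ for all $i$. Therefore $1\in M'$. Clearing denominators, we obtain a non-zero element of $\mathcal I\cap\cP$. Since $\cJ\cap\cP=\{0\}$, it follows that $\cJ=\{0\}$.\qed

\end{document}
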